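\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{facts}[thm]{Facts}
\newtheorem{appl}[thm]{Application}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nrmk}[thm]{Remark}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ranexp}{\RR_{\mathrm{an},\exp}}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
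\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\title{Uniformization of algebraic curves is $\log$-$\exp$-analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the universal covering maps of the members of an algebraic family of hyperbolic curves, restricted to Dirichlet polygons, form a family definable in the o-minimal structure $\Ranexp$. The passage from Fenchel--Nielsen coordinates to algebraic moduli and Bers' simultaneous uniformization are definable on fundamental regions as well. Near a stable curve with nodes $zw=t_j$, the accessory parameters are convergent power series in the coordinates of the base, their conjugates and the quantities $1/\log|t_j|$. A first application is a convergent expansion of the Weil--Petersson metric at the Deligne--Mumford boundary. A second is a subpolynomial bound on the number of curves of bounded height whose uniformizing data are algebraic of bounded height.
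\end{abstract}

\maketitle

\section*{Introduction}

The uses of the o-minimal structure $\Ranexp$ \cite{DM} in diophantine geometry and Hodge theory start from the definability of a covering map on a fundamental set. Peterzil and Starchenko \cite{PS04,PS13} proved this for the Weierstrass and theta functions, uniformly in the lattice. Klingler, Ullmo and Yafaev \cite{KUY} proved it for arithmetic varieties, and Bakker, Klingler and Tsimerman \cite{BKT} for period maps. Below, \textbf{definable} always means definable in $\Ranexp$ with parameters.

Which other holomorphic maps are definable? In one variable, Kaiser and Speissegger \cite{KS} continue each definable germ tending to $+\infty$ to a large domain in the Riemann surface $\LL$ of the logarithm. They show that the continuation is definable on every definable subdomain on which its argument is bounded. Conformal maps are harder to control. Kaiser \cite{Ka} obtains definability of the Riemann map, in another o-minimal structure, for semianalytic domains whose angles are irrational multiples of $\pi$. In general, a definable simply connected domain is not definably biholomorphic to the disc; see Dembner \cite[Remark 1.4]{De}.

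In this paper we answer the question for the uniformization of algebraic curves. The Definability Theorem \ref{main} says that the covering maps from the disc onto the curves of an algebraic family are definable, \emph{uniformly in the curve}. Its companion, the Moduli Theorem \ref{moduli}, says that the hyperbolic and the algebraic coordinates on the moduli space of curves are definable in terms of each other.

For a single curve, definability follows from compactness and the shape of a cusp. The difficulty lies in degenerating families, where the theorems on period maps do not apply. The uniformizing differential equation contains unknown coefficients, the \emph{accessory parameters}, which depend on the curve in a non-holomorphic way. Moreover, its monodromy around a pinched loop has eigenvalues off the unit circle. In that situation the solutions of a regular singular equation spiral, and are in general not definable; see Bakker and Mullane \cite{BM}.

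We also determine the accessory parameters near a nodal curve. Their real analyticity in the interior of moduli space is classical; see Kra \cite{Kr}. At the boundary, the first terms of the hyperbolic metric were found by Wolpert \cite{Wo} and by Obitsu and Wolpert \cite{OW}, while Wolf and Wolpert \cite{WW} showed that the natural real analytic structures there are incompatible. Complete asymptotic expansions in $\lambda=1/\log(1/|t|)$ are due to Melrose and Zhu \cite{MZ1,MZ2}; for the Weil--Petersson metric, see also Mazzeo and Swoboda \cite{MS}. Those expansions allow powers of $\log\lambda$, and they do not see terms of size $|t|$. The Expansion Theorem \ref{expansion} gives convergent series in $t$, $\bar t$ and $\lambda$, with no $\log\lambda$. Formulas of this shape are suggested by the classical limit of Liouville field theory \cite{ZZ,HJ}.

\begin{rmk}
The covering maps are not definable on the whole disc, because their fibres are infinite and discrete. Nor can $\Ranexp$ be replaced by $\RR_{\mathrm{an}}$, because the length of a pinched geodesic is asymptotic to $2\pi^2/\log(1/|t|)$.
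\end{rmk}

We give two applications. Application \ref{wp} is a convergent expansion of the Weil--Petersson metric. Application \ref{count} shows that a curve and its uniformizing data are rarely algebraic at the same time.

Section \ref{results} contains the precise statements. Sections \ref{connections} and \ref{normal} set up projective connections on degenerating curves and put them in normal form. Section \ref{univalent} contains the basic definability result, from which we derive the Definability and Moduli Theorems in Sections \ref{covering} and \ref{FN}. The Expansion Theorem and Application \ref{wp} are proved in Section \ref{convergent}, and Application \ref{count} in Section \ref{algebraic}.

\section{Main results and the ideas behind them}\label{results}

We fix $g,n\ge0$ with $2g-2+n>0$ and set $N:=3g-3+n$. The unit disc $\DD$ carries its Poincar\'e metric of curvature $-1$. We use cell decomposition, definable choice and definable triviality as in \cite{vdD}.

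An \textbf{algebraic family} is a smooth projective morphism $\bar\X\to S$ of complex quasi-projective varieties, whose fibres are connected curves of genus $g$, together with $n$ disjoint sections. Removing the sections gives $\X\to S$, with fibres $X_s$. Let $V$ be the variety of nonzero vectors tangent to these fibres. For $\xi\in V$ attached at $p\in X_s$, let $\psi_\xi:\DD\to X_s$ be the holomorphic universal covering such that $\psi_\xi(0)=p$ and $\psi_\xi'(0)$ is a positive multiple of $\xi$. Its closed \textbf{Dirichlet polygon} is
$$F_\xi:=\{\zeta\in\DD:\ |\zeta|\le|\zeta'|\text{ whenever }\psi_\xi(\zeta')=\psi_\xi(\zeta)\}.$$

\begin{thm}[Definability]\label{main}
For every algebraic family, the set $F:=\{(\xi,\zeta):\xi\in V,\ \zeta\in F_\xi\}$ and the map $F\to\X$ given by $(\xi,\zeta)\mapsto\psi_\xi(\zeta)$ are definable.
\end{thm}

In particular, the Poincar\'e metric, the hyperbolic distance and the injectivity radius of $X_s$ are definable, jointly in $s$ and the points of $X_s$.

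For the next statement, let $n=0$. Let $\T$ be the Teichm\"uller space of a closed surface $\Sigma$ of genus $g$, and let $\M_g$ be the quasi-projective moduli space. A pants decomposition gives Fenchel--Nielsen coordinates $(\ell_i,\tau_i)$ on $\T$, in which a Dehn twist adds $\ell_i$ to $\tau_i$. A \textbf{Bers region} is a set
$$\B=\{0<\ell_i\le L,\ |\tau_i|\le L\ell_i\ \text{ for all } i\},$$
regarded as a subset of $\RR^{2N}$. Finitely many Bers regions cover $\M_g$ \cite[Chapter 5]{Bu}. For $\sigma,\sigma'\in\T$, let $\rho_{\sigma,\sigma'}:\pi_1(\Sigma)\to\mathrm{PSL}_2(\CC)$ be the quasi-Fuchsian representation that uniformizes $\sigma$ and the mirror image of $\sigma'$.

\begin{thm}[Moduli]\label{moduli}
Let $\B$ and $\B'$ be Bers regions.
\begin{enumerate}
\item The projection $\B\to\M_g$ is definable.
\item For each $\gamma\in\pi_1(\Sigma)$, the function $(\sigma,\sigma')\mapsto\tr^2\rho_{\sigma,\sigma'}(\gamma)$ is definable on $\B\times\B'$.
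\end{enumerate}
\end{thm}

We return to arbitrary $n$. A \textbf{degeneration} is a holomorphic family $\pi:\bar\X\to B$ of stable $n$-pointed curves of genus $g$ over a polydisc $B$ centred at $0$, whose general fibre is smooth. We write $X_b$ for the fibre over $b$ with its nodes and marked points removed. After shrinking $B$, the nodes of the central fibre have neighbourhoods
$$\{(z,w,b):\ |z|<1,\ |w|<1,\ zw=t_j(b)\},\qquad j=1,\dots,k,$$
called \textbf{necks}, where $t_j$ is holomorphic and $t_j(0)=0$. The smooth fibres lie over $B^*:=\{t_1\cdots t_k\ne0\}$. On $B^*$ we set
$$\lambda_j:=\frac1{\log(1/|t_j|)}.$$
A function on $B^*$ is \textbf{log-convergent} if, near $0$, it is a convergent power series in $b$, $\bar b$ and $\lambda=(\lambda_1,\dots,\lambda_k)$.

The accessory parameters $c(b)\in\CC^N$ are the coordinates of the uniformizing equation of $X_b$ in a holomorphic frame; see Definition \ref{accessory}. Let $\ell_j(b)$ be the length of the closed geodesic of $X_b$ that goes around the $j$th neck.

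\begin{thm}[Expansion]\label{expansion}
For every degeneration, the following hold for $b\in B^*$ near $0$.
\begin{enumerate}
\item The accessory parameters $c(b)$ are log-convergent.
\item There are log-convergent real functions $\alpha_j,\alpha_j'$ such that
$$\ell_j=\frac{2\pi^2}{\log(1/|t_j|)+\alpha_j+\alpha_j'}.$$
\item Near each point of $X_0$, the conformal factor of the Poincar\'e metric of $X_b$ is a real analytic function of the fibre coordinate, $b$ and $\lambda$.
\item Near the $j$th node, the Poincar\'e metric is
$$\frac{\mu_j}{\sin\big(\mu_j(\alpha_j-\log|\zeta|)\big)}\,\frac{|d\zeta|}{|\zeta|},\qquad \mu_j=\frac{\ell_j}{2\pi},$$
where $\zeta=z\exp\phi_j(z,w,b,c(b))$ and $\phi_j$ is holomorphic.
\end{enumerate}
\end{thm}

This also gives a continuation statement of the kind studied in \cite{KS}. One may replace $t_j$ and $\bar t_j$ by independent points of $\LL$, with arbitrary arguments, and the series then describes quasi-Fuchsian groups (Corollary \ref{continuation}).

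The base of the Kuranishi family of a stable curve has coordinates $(t_1,\dots,t_k,s_1,\dots,s_{N-k})$, where the $t_j$ are as above \cite[Chapter XI]{ACG}.

\begin{appl}\label{wp}
On the base of the Kuranishi family of any stable pointed curve, the coefficients of the Weil--Petersson metric in the coframe $dt_j/t_j$, $ds_i$ are log-convergent.
\end{appl}

For the second application, call a point \textbf{$(d,H)$-algebraic} if its coordinates (in projective space, their ratios) are algebraic numbers of degree at most $d$ and absolute multiplicative height at most $H$. We consider two kinds of uniformizing data.

For $n\ge4$, let $e_1,\dots,e_{n-1}\in\CC$ be distinct, with $e_{n-2}=0$ and $e_{n-1}=1$. The Schwarzian derivative of the inverse of a universal covering $\DD\to\CC\setminus\{e_1,\dots,e_{n-1}\}$ has the form
$$\sum_{i=1}^{n-1}\left(\frac1{2(z-e_i)^2}+\frac{c_i(e)}{z-e_i}\right).$$
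The $c_i(e)$ are the classical accessory parameters of Poincar\'e and Klein.

For a closed surface $\Sigma$, fix a projective embedding of $\M_g$ over $\mathbb Q$. Fix also a finite set $\Lambda\subseteq\pi_1(\Sigma)\setminus\{1\}$ whose traces generate the ring of $\mathrm{SL}_2(\CC)$-characters. For $\sigma\in\T$, let $[\sigma]$ be its image in $\M_g$, and let $\tr(\sigma):=(2\cosh(\ell_\gamma(\sigma)/2))_{\gamma\in\Lambda}$ be the traces of its Fuchsian group.

\begin{appl}\label{count}
Let $d\ge1$ and $\epsilon>0$, and let $\B$ be a Bers region. As $H\to\infty$:
\begin{enumerate}
\item there are $O(H^\epsilon)$ tuples $e$ such that $e$ and $c(e)$ are both $(d,H)$-algebraic;
\item there are $O(H^\epsilon)$ points $\sigma\in\B$ such that $[\sigma]$ and $\tr(\sigma)$ are both $(d,H)$-algebraic.
\end{enumerate}
\end{appl}

The proofs rest on one observation. In a suitable coordinate $\zeta$ on a neck, the developing map of a projective structure is $\zeta^{i\mu}$, and its argument varies by about $|\mu|\log(1/|t|)$ across the neck. Unbounded variation would rule out definability. But if the developing map is \emph{injective}, the Kraus--Nehari inequality gives $\mu=O(1/\log(1/|t|))$. So the bounded argument condition of \cite{KS} holds automatically. All injective developing maps therefore belong to one definable family, and within that family the uniformizing ones are singled out by a first-order condition.

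\section{Projective connections on degenerating curves}\label{connections}

We write $\{f,z\}:=f'''/f'-\frac32(f''/f')^2$ for the Schwarzian derivative. A \textbf{projective connection} $P$ on a Riemann surface assigns a holomorphic function $Q_z$ to each local coordinate $z$, subject to
\begin{equation}\label{transform}
Q_z=Q_{\tilde z}\cdot(d\tilde z/dz)^2+\tfrac12\{\tilde z,z\}.
\end{equation}
A \textbf{chart} of $P$ is a locally injective holomorphic map $f$ from an open set to $\PP^1$ such that $\{f,z\}=2Q_z$. Locally, $f$ is a quotient of two independent solutions of
\begin{equation}\label{ode}
y''+Q_zy=0,
\end{equation}
and it is unique up to a M\"obius transformation. Continuing a chart along paths gives the \textbf{developing map} on the universal cover, and the \textbf{holonomy} representation; see \cite{Du}. We call $P$ \textbf{univalent} if its developing map is injective. The \textbf{Fuchsian} connection is the one whose charts include the local inverses of a universal covering by $\DD$. It is univalent.

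\begin{fact}[Kraus--Nehari \cite{Ne}]\label{nehari}
If $P$ has an injective chart on the disc $|z-z_0|<R$, then $|Q_z(z_0)|\le3/R^2$.
\end{fact}

Now fix a degeneration; we shrink $B$ whenever convenient. Each marked point of the central fibre has a neighbourhood $\{(z,b):|z|<1\}$, called a \textbf{cusp}, in which the marked section is $z=0$. We take the necks and cusps pairwise disjoint. A \textbf{box} is an open set with coordinates $\{(z,b):|z|<1\}$ that contains no node and no marked point.

On necks and cusps we use the coordinate $u:=\log z$. On a neck, $\log w=\log t_j-u$ gives the same function $Q_u$. For $b\in B^*$, stability implies that a loop around a neck or cusp has infinite order in $\pi_1(X_b)$, and that a loop around a neck is not homotopic into a puncture. Hence the strip $\log|t_j|<\re u<0$ of a neck, and the half-plane $\re u<0$ of a cusp, embed in the universal cover of $X_b$.

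A holomorphic family of projective connections on the fibres $X_b$ is \textbf{admissible} if $Q_u$ extends holomorphically over each neck and each cusp, and vanishes along the marked sections. We use the same word for a connection on a single fibre. Let $\omega$ be the relative dualizing sheaf, and let $D$ be the divisor of marked points.

\begin{lemma}\label{frame}
There are an admissible family $P^0$ and sections $\varphi_1,\dots,\varphi_N$ of $\omega^2(D)$ such that, for each $b\in B$, the admissible connections on $X_b$ are parametrized bijectively by
$$P_{b,c}:=P^0_b+c_1\varphi_{1,b}+\dots+c_N\varphi_{N,b},\qquad c\in\CC^N.$$
\end{lemma}

\begin{proof}
Admissible families exist locally on $\bar\X$. The sheaf $\omega^2(D)$ is generated by $du^2$ on a neck and by $z\,du^2$ on a cusp. So, by \eqref{transform}, admissible families form a torsor under $\omega^2(D)$.

On each fibre, $H^1(\omega^2(D))$ is dual to $H^0(\omega(D)^{-1})$, which vanishes because $\omega(D)$ is ample. By Grauert's theorem and Riemann--Roch, $R^1\pi_*\omega^2(D)=0$, and $\pi_*\omega^2(D)$ is free of rank $N$ and commutes with base change. Since $B$ is Stein, $H^1(\bar\X,\omega^2(D))=0$, so the torsor has a section.
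\end{proof}

For a univalent connection on a smooth fibre, Fact \ref{nehari} gives $|Q_u|\le3/\log^2|z|$ on each cusp. So every univalent connection is admissible. For the same reason, the Fuchsian connections of the components of $X_0$ have $Q_u\to0$ at every end, and together they form an admissible connection on $X_0$.

\begin{df}\label{accessory}
For $b\in B^*\cup\{0\}$, the \textbf{accessory parameters} of $X_b$ are the unique $c(b)\in\CC^N$ such that $P_{b,c(b)}$ is Fuchsian.
\end{df}

Another choice in Lemma \ref{frame} changes $c$ by an affine transformation that is holomorphic in $b$. This does not affect any of our statements.

\begin{nrmk}\label{evaluation}
Choose $N$ boxes whose centres in $X_0$ are not all zeros of any nonzero linear combination of the $\varphi_i$. For $b$ near $0$, the vector $c$ is then an affine function, with coefficients holomorphic in $b$, of the values at $z=0$ of the functions $Q_z$ of $P_{b,c}$ in these boxes.
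\end{nrmk}

We write $a=(b,c)$ and $P_a=P_{b,c}$. On the $j$th neck, we extend the function $Q_u$ of $P_a$ to a holomorphic function $Q_j(z,w,a)$ on the ambient product of discs, affine in $c$.

\section{A normal form on the neck}\label{normal}

Set $\partial:=z\,\partial/\partial z-w\,\partial/\partial w$. On each curve $zw=t$, this operator is $d/du$. The next lemma is a Floquet reduction that remains holomorphic at $t=0$.

\begin{lemma}\label{floquet}
Let $Q(z,w,a)$ be holomorphic near $(0,0,a_0)$, with $Q(0,0,a_0)=0$. There are $r\in(0,1)$, a neighbourhood $A$ of $a_0$, and holomorphic functions $\phi(z,w,a)$ and $\kappa(t,a)$ for $|z|,|w|<r$, $|t|<r^2$ and $a\in A$, such that
\begin{equation}\label{nf}
Q=\kappa(zw,a)\,(1+\partial\phi)^2+\frac12\,\frac{\partial^3\phi}{1+\partial\phi}-\frac34\left(\frac{\partial^2\phi}{1+\partial\phi}\right)^2.
\end{equation}
Moreover, $|\phi|,|\partial\phi|,|\kappa|\le1/10$ and $\kappa(0,a)=Q(0,0,a)$.
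\end{lemma}

\begin{proof}
Let $\A$ be the Banach algebra of series $\sum f_{ij}z^iw^j$ with norm $\sum|f_{ij}|r^{i+j}$. Write $\A=\A_0\oplus\A_1$, where $\A_0$ contains the terms with $i=j$ and $\A_1$ the others. Since $\partial(z^iw^j)=(i-j)z^iw^j$, the operator $\partial$ has an inverse $I$ on $\A_1$, of norm at most $1$. For small $\kappa\in\A_0$ and $\chi\in\A_1$, put
$$\Phi(\kappa+\chi):=\kappa(1+2I^2\chi)^2+\frac{\chi}{1+2I^2\chi}-3\left(\frac{I\chi}{1+2I^2\chi}\right)^2.$$
This is the right side of \eqref{nf} for $\phi=2I^3\chi$.

The map $\Phi$ is holomorphic, $\Phi(0)=0$, and its derivative at $0$ is the identity. So it has a holomorphic inverse on some ball about $0$, with values of norm at most $1/20$. Rescaling $z$ and $w$ shows that the radius of this ball does not depend on $r$. Since $Q(0,0,a_0)=0$, the series $Q(\cdot,\cdot,a)$ lies in the ball when $r$ and $A$ are small, and it depends holomorphically on $a$. This gives $\kappa$ and $\phi$. The last assertion follows by evaluating at $z=w=0$, where all elements of $\A_1$ vanish.
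\end{proof}

Suppose that $a_0=(0,c_0)$ satisfies $Q_j(0,0,a_0)=0$ for all $j$. We apply the lemma to each $Q_j$, and we write $\kappa_j(a)$ for $\kappa(t_j(b),a)$. We also apply it to each cusp, regarding $Q_u$ as independent of $w$ and then setting $w=0$; there $\kappa=0$. We may use the same $r$ and $A$ throughout. In all cases we call
$$v:=u+\phi$$
the \textbf{normal coordinate}. It has the following properties.

\begin{itemize}
\item[(N1)] On the strip or half-plane where $|z|,|w|<r$, the map $u\mapsto v$ is injective and commutes with translation by $2\pi i$. Its image contains every vertical line through a value $v(u)$ with $|z|,|w|\le r/2$.
\item[(N2)] In the coordinate $v$, the connection $P_a$ is the constant $\kappa$. So it has the chart
\begin{equation}\label{chart}
\big[\,v\,\mathrm s(\kappa v^2):\mathrm c(\kappa v^2)\,\big],
\end{equation}
where $\mathrm s(y):=\sin(\sqrt y)/\sqrt y$ and $\mathrm c(y):=\cos\sqrt y$ are entire.
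\end{itemize}
Indeed, (N1) follows from $|\phi|,|\partial\phi|\le1/10$ and the contraction principle, and (N2) follows by comparing \eqref{nf} with \eqref{transform}. On the side of a neck where $w$ is the coordinate, (N2) also holds for $v':=\log w-\phi$. When $t_j\neq0$, we have $v'=\log t_j-v$.

\section{Univalent connections have definable charts}\label{univalent}

Let $\U\subseteq B^*\times\CC^N$ be the set of $a$ for which $P_a$ is univalent.

\begin{lemma}\label{bounds}
After shrinking $B$, the set $\U$ is bounded. If $a_0=(0,c_0)$ lies in the closure of $\U$, then $Q_j(0,0,a_0)=0$ for all $j$, and
\begin{equation}\label{key}
|\kappa_j(a)|\le13\,\lambda_j(b)^2
\end{equation}
for all $a\in\U$ near $a_0$.
\end{lemma}

\begin{proof}
Let $a\in\U$. On each box, $P_a$ has an injective chart. So Fact \ref{nehari} and Remark \ref{evaluation} bound $c$.

The connection $P_a$ also has an injective chart on the strip of the $j$th neck, which has width $1/\lambda_j$. Fact \ref{nehari}, applied on the middle line of the strip, gives
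$$|Q_j(\sqrt{t_j},\sqrt{t_j},a)|\le12\lambda_j^2.$$
Letting $a\to a_0$, we obtain $Q_j(0,0,a_0)=0$, so Lemma \ref{floquet} applies at $a_0$. For $a$ near $a_0$ it gives
$$\kappa_j(a)=Q_j(0,0,a)+O(|t_j|)=Q_j(\sqrt{t_j},\sqrt{t_j},a)+O(|t_j|^{1/2}).$$
Since $|t_j|^{1/2}=o(\lambda_j^2)$, this proves \eqref{key}.
\end{proof}

From here through Section \ref{FN}, each degeneration is the restriction to a polydisc of a projective algebraic family of stable curves. Holomorphic functions on open subsets of $\bar\X\times\CC^N$ are then definable on compact subanalytic subsets.

Fix $a_0$ as in Lemma \ref{bounds}. The \textbf{thin parts} are the subsets $\{|z|,|w|<r/2\}$ of the necks and $\{0<|z|<r/2\}$ of the cusps. Let $K\subseteq\bar\X$ be the complement of the subsets $\{|z|,|w|<r/4\}$ of the necks and $\{|z|<r/4\}$ of the cusps. Then $K$ is proper over $B$. So, over a neighbourhood of $0$, it is covered by the \textbf{cores} $\{|z|\le1/100\}$ of finitely many boxes.

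A \textbf{patch} is one of the following finitely many sets:
\begin{itemize}
\item the subset $\{|z|<1/2\}$ of one of these boxes;
\item a thin part with the points $z\in\RR_{>0}$, or the points $z\in\RR_{<0}$, removed.
\end{itemize}
For $b\in B^*$ near $0$, the fibres $W_b$ of the patches $W$ are connected, simply connected open sets that cover $X_b$.

We shrink $A$ to a compact polydisc about $a_0$, small enough for all of the above and for $\lambda_j\le1/8$. Then we set
$$\Omega:=\{a=(b,c)\in A:\ b\in B^*\text{ and \eqref{key} holds for all }j\}.$$
We call such a set $\Omega$ a \textbf{window}. Windows are definable.

\begin{prop}\label{atlas}
\begin{enumerate}
\item Over some neighbourhood of $0\in B$, finitely many windows cover $\U$.
\item For each window $\Omega$ and each of its patches $W$, there is a definable family $(f_{W,a})_{a\in\Omega}$ such that $f_{W,a}:W_b\to\PP^1$ is a chart of $P_a$.
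\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from Lemma \ref{bounds} and compactness.

For (2), first let $W$ come from a box. We take the quotient of two solutions of \eqref{ode} with fixed initial conditions at $z=0$. These solutions are holomorphic in $(z,a)$ near the compact set $\{|z|\le1/2\}\times A$, so they are definable on it.

Now let $W$ be a slit thin part. We choose the branch $\arg z\in(0,2\pi)$ or $\arg z\in(-\pi,\pi)$, which makes $v=\log|z|+i\arg z+\phi$ definable, and we take the chart \eqref{chart}. On a cusp, this chart is $v$ itself. On the $j$th neck we have $|v|\le1/\lambda_j+8\le2/\lambda_j$, so that
$$|\kappa_jv^2|\le52$$
by \eqref{key}. Thus $\mathrm s$ and $\mathrm c$ are evaluated only on a fixed compact disc, where they are definable.
\end{proof}

A \textbf{chain} of length $m$ in $X_b$ consists of points $p_0,\dots,p_m$ and patches $W^1,\dots,W^m$ with $p_{i-1},p_i\in W^i_b$. It determines a homotopy class of paths from $p_0$ to $p_m$.

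\begin{lemma}\label{chains}
Let $\Omega$ be a window. For fixed $m$, the continuation of a chart $M_1\circ f_{W^1,a}$ along a chain of length $m$ is definable in terms of $a\in\Omega$, the M\"obius transformation $M_1$ and the chain. Consequently, continuation along any definable family of paths is definable.
\end{lemma}

\begin{proof}
The continuation is $M_m\circ f_{W^m,a}$, where $M_{i+1}$ is determined by the first-order condition that $M_{i+1}\circ f_{W^{i+1},a}$ and $M_i\circ f_{W^i,a}$ agree near $p_i$. For a definable family of paths, o-minimality bounds the number of components of the preimage of each patch. So the paths can be subdivided into chains of bounded length.
\end{proof}

\section{Definable covering maps}\label{covering}

We first reduce the Definability Theorem to windows. Given an algebraic family, we may assume that $S$ is irreducible. By stable reduction \cite[2.24]{dJ} and resolution of singularities, there are a smooth projective variety $T$, a projective family of stable pointed curves over $T$, and a surjective morphism $T^\circ\to S$ from a dense Zariski open subset of $T$, such that the family over $T^\circ$ is the pullback of the given one.

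Definability descends along this surjection, and $T$ is compact. So it suffices to treat the smooth fibres of a degeneration, for $b$ near $0$. By Proposition \ref{atlas}(1), it suffices to treat those $b$ for which $(b,c(b))$ lies in a given window $\Omega$.

We need the shape of the metric in the normal coordinate. We write $x:=\re v$.

\begin{lemma}\label{shape}
Let $a=(b,c)\in A$.
\begin{enumerate}
\item Consider a punctured disc about a marked point or about a branch of a node, on which $\kappa=0$. A metric on it that is locally the pullback of the metric of $\DD$ by charts of $P_a$ has the form $|dv|/(R-x)$ with $R\in\RR$.
\item Let $b\in B^*$, and let $P_a$ be Fuchsian. Set $\mu:=\ell_j/2\pi$. Then $4\kappa_j=\mu^2$, and on the part $|z|,|w|<r$ of the $j$th neck the Poincar\'e metric is
$$\frac{\mu\,|dv|}{\sin\mu(\alpha-x)}$$
for some $\alpha\in\RR$, with $0<\mu(\alpha-x)<\pi$ throughout.
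\end{enumerate}
\end{lemma}

\begin{proof}
(1) The charts are M\"obius functions of $v$. So, on the universal cover of the punctured disc, the metric is the Poincar\'e metric of a round disc $\Delta$ in the $v$-sphere. A round disc is determined by the germ of its metric at any point, so $\Delta+2\pi i=\Delta$. Since $\Delta$ contains a left half-plane, it is itself a left half-plane.

(2) The holonomy around the neck is hyperbolic, with translation length $\ell_j$. So there is a chart $f$, with values in the upper half-plane, such that $f(v+2\pi i)=e^{\ell_j}f(v)$. If $\kappa_j=0$, this holonomy would be parabolic. Hence $\kappa_j\ne0$, and the functions $e^{-i\nu v}$ with $\nu^2=4\kappa_j$ are charts in which the holonomy fixes $0$ and $\infty$.

It follows that $f=Ce^{-i\nu v}$ for one such $\nu$, with $e^{2\pi\nu}=e^{\ell_j}$. Since $|\nu|<1$, we get $\nu=\mu$. Therefore $\arg f=\mu(\alpha-x)\in(0,\pi)$ for some real $\alpha$, and $|df|/\im f$ has the stated form.
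\end{proof}

\begin{lemma}\label{fuchsian}
The set of $a\in\Omega$ for which $P_a$ is Fuchsian is definable. For such $a$, the germ of $\psi_\xi^{-1}$ that sends the base point of $\xi$ to $0$ is $M\circ f_{W,a}$, where $M$ depends definably on $(a,\xi)$ and $W$ is any patch containing that point.
\end{lemma}

\begin{proof}
Consider the following first-order condition on $a$ and on M\"obius transformations $M_W$, one for each patch:
\begin{itemize}
\item[$(\ast)$] each $M_W\circ f_{W,a}$ takes its values in $\DD$, and the pullbacks of the metric of $\DD$ by these maps agree on all overlaps.
\end{itemize}
If $P_a$ is Fuchsian, then such $M_W$ exist, because the sets $W_b$ are connected and simply connected.

Conversely, $(\ast)$ produces a conformal metric of curvature $-1$ on $X_b$. It is complete by Lemma \ref{shape}(1), so it is the Poincar\'e metric. The maps $M_W\circ f_{W,a}$ are then local inverses of universal coverings, and $P_a$ is Fuchsian. Composing with an automorphism of $\DD$ gives the normalization required by $\xi$.
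\end{proof}

It remains to see that chains of bounded length reach all of the Dirichlet polygon. A geodesic segment is \textbf{minimizing} if its length is the distance between its endpoints.

\begin{lemma}\label{geodesics}
There is an $m$ such that, whenever $a=(b,c)\in\Omega$ is Fuchsian, every minimizing segment in $X_b$ is homotopic, with fixed endpoints, to a chain of length at most $m$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a minimizing segment from $p$ to $p'$. We distinguish three cases.
\medskip

\noindent\textbf{Case 1:} $p$ and $p'$ lie in the same core. Let $h$ be an inverse branch of a universal covering, defined on the fibre of the box, with $h(p)=0$. Then $h$ is injective. We apply Koebe's theorems on the disc $|z-p|<1/2$. They show that the image of $h$ contains the disc $|\zeta|<|h'(p)|/8$, and that
$$|h(p')|\le|h'(p)|\,\frac{|p'-p|}{(1-2|p'-p|)^2}<\frac{|h'(p)|}8,$$
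because $|p'-p|\le1/50$. The covering is injective on the image of $h$, so $h(p')$ is the unique preimage of $p'$ of least modulus. Hence $\gamma$ is homotopic to a chain of length $1$.
\medskip

\noindent\textbf{Case 2:} $\gamma$ lies in a thin part. By Lemma \ref{shape}, the metric there is $|dv|$ times a function of $x$. Let $\delta$ be the net change of $\im v$ along $\gamma$, and suppose that $\delta>\pi$. Keep $x$ unchanged along $\gamma$, and multiply the increment of $\im v$ by $(\delta-2\pi)/\delta$, which has absolute value less than $1$. By (N1), this defines a path in $X_b$. It joins $p$ to $p'$ and is shorter than $\gamma$, a contradiction. The case $\delta<-\pi$ is symmetric.

So the net change of $\arg z$ has absolute value less than $2\pi$. A path in a thin part along which $\arg z$ ranges over an interval of length less than $\pi$ lies in a patch. Hence $\gamma$ is homotopic to a chain of length $2$.
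\medskip

\noindent\textbf{Case 3:} $\gamma$ is arbitrary. Let $q$ be the number of cores. Follow $\gamma$ until it first meets a core, and then pass to the last point of $\gamma$ in that core. Repeat this with the cores not yet used. This cuts $\gamma$ into at most $q$ segments as in Case 1 and at most $q+1$ others. Apart from their endpoints, the latter avoid all cores, and hence $K$. So each of them lies in a thin part, and we can take $m=3q+2$.
\end{proof}

\begin{proof}[Proof of the Definability Theorem]
Let $m$ be as in Lemma \ref{geodesics}. Let $E_\xi\subseteq\DD$ be the set of endpoints of the lifts, starting at $0$, of the chains of length at most $m$ that start at the base point of $\xi$. By Lemmas \ref{chains} and \ref{fuchsian}, the sets $E_\xi$ and the restrictions of $\psi_\xi$ to them form definable families.

If $\zeta\in F_\xi$, then $\psi_\xi$ maps the radius $[0,\zeta]$ to a minimizing segment. So $F_\xi\subseteq E_\xi$. Since $F_\xi$ meets every fibre of $\psi_\xi$, it consists of those points of $E_\xi$ that have least modulus among the points of $E_\xi$ with the same image. This is a first-order condition.
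\end{proof}

\section{Fenchel--Nielsen coordinates and simultaneous uniformization}\label{FN}

In this section, $n=0$. We let $\X\to S$ be the universal curve with level $3$ structure. Then $S\to\M_g$ is finite and surjective, and there is a universal covering $\Pi:\T\to S$. We fix generators $\gamma_1,\dots,\gamma_{2g}$ of $\pi_1(\Sigma)$.

\begin{lemma}\label{generators}
For each Bers region $\B$, there is an $m$ such that, on every $\sigma\in\B$, the $\gamma_i$ are represented by loops with a common base point, each made of at most $m$ minimizing segments.
\end{lemma}

\begin{proof}
All bounds depend only on $\B$ and the generators. Cut each pair of pants into two right-angled hexagons along its three seams, and take an endpoint of a seam as base point. The twists satisfy $|\tau_j|\le L\ell_j$. So each $\gamma_i$ is represented by a bounded number of seams and of arcs along the pants curves, where an arc along a curve of length $\ell$ has length $O(\ell)$.

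Let $\mathrm w(\ell):=\operatorname{arcsinh}(1/\sinh(\ell/2))$. By the collar theorems \cite[Section 4.1]{Bu}, the collars of half-width $\mathrm w(\ell_j)$ about the pants curves are embedded and disjoint. Outside them, the injectivity radius is bounded below, since every sufficiently short simple closed geodesic is a pants curve.

An arc of length at most $\min\{\ell/2,\mathrm w(L)\}$ along a pants curve of length $\ell$ is minimizing. Indeed, a shorter competitor would stay in the collar, where projection to the central geodesic does not increase length. This deals with the arcs.

A seam joining two boundary curves of lengths $\ell$ and $\ell'$, in a pair of pants with third boundary length $\ell''$, has length $d$ given by
$$\cosh d=\frac{\cosh(\ell''/2)+\cosh(\ell/2)\cosh(\ell'/2)}{\sinh(\ell/2)\sinh(\ell'/2)}.$$
Hence $d\le\mathrm w(\ell)+\mathrm w(\ell')+O(1)$. The two end portions of the seam, inside the collars, are minimizing, because they realize the distance to the central geodesic. The middle portion has bounded length and lies outside the collars, so it splits into boundedly many minimizing segments.
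\end{proof}

\begin{proof}[Proof of the Moduli Theorem, part (1)]
The Fenchel--Nielsen construction gives Fuchsian representations $\rho_\sigma:\pi_1(\Sigma)\to\Aut(\DD)$. Each $\rho_\sigma(\gamma_i)$ is a fixed product of right-angle rotations and of translations by seam lengths, by half-lengths of pants curves and by twists. So it is definable in $\sigma$.

For $\xi\in V$, let $\Gamma_\xi$ be the deck group of $\psi_\xi$. By Lemmas \ref{chains}, \ref{fuchsian} and \ref{geodesics}, there is a definable family of subsets $\Gamma'_\xi\subseteq\Gamma_\xi$ that contain the classes of all loops made of at most $m$ minimizing segments, with $m$ as in Lemma \ref{generators}. Consider the following definable condition on $(\sigma,s)\in\B\times S$: for some $\xi$ tangent to $X_s$, some conjugate of $\rho_\sigma$ under $\Aut(\DD)$ sends every $\gamma_i$ into $\Gamma'_\xi$.

If $X_s$ is isomorphic to $\sigma$, the condition holds by Lemma \ref{generators}. Conversely, if it holds, then a conjugate of the image of $\rho_\sigma$ is a subgroup of $\Gamma_\xi$ of the same covolume. The two groups are then equal, so $X_s$ is isomorphic to $\sigma$. Thus the graph of $\B\to\M_g$ is definable.
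\end{proof}

For part (2), and for later use, we recall the basic properties of simultaneous uniformization; see \cite{Be,Du,Mc}. We write $\bar\T$ for $\T$ with the conjugate complex structure.

\begin{facts}\label{bers}
Parts (1) and (2) hold for every $(g,n)$, and parts (3) and (4) for $n=0$.
\begin{enumerate}
\item For $\sigma,\sigma'\in\T$ there is a univalent connection $P_{\sigma,\sigma'}$ on $\sigma$ with holonomy $\rho_{\sigma,\sigma'}$. It depends holomorphically on $(\sigma,\sigma')\in\T\times\bar\T$, is invariant under the diagonal action of the mapping class group, and is Fuchsian when $\sigma=\sigma'$. The representation $\rho_{\sigma',\sigma}$ is the complex conjugate of $\rho_{\sigma,\sigma'}$, up to conjugation.
\item For fixed $\sigma$, the map $\sigma'\mapsto P_{\sigma,\sigma'}$ embeds $\bar\T$ as a bounded domain in the affine space of admissible connections on $\sigma$.
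\item The map $(\sigma,\sigma')\mapsto\rho_{\sigma,\sigma'}$ is a homeomorphism onto an open subset of the $\mathrm{PSL}_2(\CC)$-character variety.
\item (Hejhal \cite{He}) The holonomy map, from marked surfaces with a projective connection to the character variety, is a local homeomorphism.
\end{enumerate}
\end{facts}

\begin{proof}[Proof of the Moduli Theorem, part (2)]
By part (1), the graph of $\Pi$ over $\B$ is contained in a definable set with finite fibres over $\B$. Over each cell of a suitable decomposition, that set is a disjoint union of graphs of continuous definable maps, and the continuous map $\Pi$ is one of them. So $\Pi$ is definable on $\B$.

Choose $T^\circ\to S$ as in Section \ref{covering}, together with a definable section. We can decompose $\B$ into finitely many cells $C$ with two properties. First, the curves $\sigma\in C$ are the fibres $X_{b(\sigma)}$ of a single degeneration, where $\sigma\mapsto b(\sigma)$ is continuous and definable and takes values in a neighbourhood as in Proposition \ref{atlas}(1). Second, this family is definably trivial over $C$. The marked generators $\gamma_i$ are then represented by definable families of loops.

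Let $\Omega$ be the union of the finitely many windows for this degeneration. By Lemma \ref{chains}, the holonomy $\mathrm{hol}(\sigma,c)$ of $P_{b(\sigma),c}$ is definable, up to conjugation, on the set where $(b(\sigma),c)\in\Omega$. Let $C'$, $b'$ and $\Omega'$ be similar data for $\B'$.

Let $E$ be the definable set of all $(\sigma,c,\sigma',c')$ such that $\sigma\in C$, $\sigma'\in C'$, $(b(\sigma),c)\in\Omega$, $(b'(\sigma'),c')\in\Omega'$, and $\mathrm{hol}(\sigma,c)$ is conjugate to the complex conjugate of $\mathrm{hol}(\sigma',c')$. The connections $P_{\sigma,\sigma'}$ and $P_{\sigma',\sigma}$ are univalent, so they define a continuous section of $E\to C\times C'$. Its image $G$ is closed in $E$.

We claim that $G$ is also open in $E$. Take a point $(\sigma,c,\sigma',c')\in E$ close to a given point of $G$. By Fact \ref{bers}(3), we have $\mathrm{hol}(\sigma,c)=\rho_{\sigma_1,\sigma_1'}$ for a nearby pair $(\sigma_1,\sigma_1')$. By Fact \ref{bers}(4), the two marked connections defined by our point are $P_{\sigma_1,\sigma_1'}$ and $P_{\sigma_1',\sigma_1}$. So the point lies in $G$.

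Thus $G$ is a union of connected components of $E$, and is therefore definable. On $G$, the holonomy $\mathrm{hol}(\sigma,c)$ is $\rho_{\sigma,\sigma'}$.
\end{proof}

\section{Accessory parameters are log-convergent}\label{convergent}

We now consider an arbitrary degeneration. We shall write the uniformization problem as a real analytic system of equations in which $\lambda$ is an independent variable, and apply the implicit function theorem.

A \textbf{density} of a projective connection is an expression
$$\eta=\sum_{i,l=1}^2h_{il}\,y_i\,\bar{y_l},$$
where $y_1,y_2$ are local solutions of \eqref{ode} with Wronskian $1$, and $h$ is a Hermitian matrix. The solutions transform like $(dz)^{-1/2}$. So $|dz|/\eta$ does not depend on the coordinate, and densities can be continued along all paths. Direct computation gives
\begin{equation}\label{density}
\eta_{zz}+Q_z\eta=0\qquad\text{and}\qquad\eta^2\Delta\log\eta=4\det h,
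\end{equation}
the latter wherever $\eta>0$. The left side of the second equation is the curvature of $|dz|/\eta$. The Poincar\'e metric is $|dz|/\eta$ for a single-valued density of the Fuchsian connection, namely $\eta=(1-|f|^2)/(2|f'|)$, where $f$ is a local inverse of a universal covering.

Let $Y_1,\dots,Y_q$ be the components of $X_0$, and put $c_0:=c(0)$. The normal coordinates of Section \ref{normal} are available at $a_0:=(0,c_0)$. For each $\nu$, choose a box centred at a point $p_\nu\in Y_\nu$. In it, take the solutions $y_1,y_2$ for $P_{b,c}$ with fixed initial conditions at $z=0$. A Hermitian matrix $h_\nu$ then determines a density $\eta_\nu$, and we write $h=(h_1,\dots,h_q)$. For $b\in B^*\cup\{0\}$, let $h(b)$ be the matrices of the Poincar\'e metric of $X_b$.

\begin{fact}[see \cite{Wo,HK}]\label{continuity}
As $b\to0$ in $B^*$, the Poincar\'e metrics of the $X_b$ converge to those of the $Y_\nu$, locally uniformly in each box.
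\end{fact}

In a box, the inverse branches of the universal coverings, normalized at $z=0$, form a normal family. By Fact \ref{continuity}, it has only one limit as $b\to0$. So the metrics and the Fuchsian connections converge with all derivatives, and Remark \ref{evaluation} gives
\begin{equation}\label{limit}
(c(b),h(b))\longrightarrow(c_0,h(0))\qquad\text{as }b\to0.
\end{equation}

A path in $Y_\nu$ is covered by finitely many boxes. So it determines paths in the nearby fibres, and the continuation of $\eta_\nu$ along them is real analytic in $(b,c,h_\nu)$. We choose finitely many loops generating $\pi_1(Y_\nu,p_\nu)$. For the $z$-branch of the $j$th node, we also choose a point $z_0$ with $0<|z_0|<r/2$, and a path to it from the appropriate $p_\nu$.

Continue $\eta_\nu$ along this path, and let $\eta$ be the result, expressed in the normal coordinate $v$. With $x=\re v$, we define
$$\alpha_j(b,c,h):=\Big[x+\Theta\big(\re\kappa_j,\,-\eta/\eta_x\big)\Big]_{z=z_0},$$
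where
$$\Theta(\kappa,s):=\frac{\arctan(2\sqrt\kappa\,s)}{2\sqrt\kappa}=\sum_{i\ge0}\frac{(-4\kappa)^is^{2i+1}}{2i+1}.$$
At $(0,c_0,h(0))$ we have $\kappa_j=0$, and $\eta=R-x$ by Lemma \ref{shape}(1). So $\alpha_j$ is real analytic near that point. We define $\alpha_j'$ in the same way on the $w$-branch, using the coordinate $v'$.

Now regard $(b,\lambda)\in B\times\RR^k$ as independent variables, and consider the following real analytic system in the unknowns $(c,h)$:
\begin{itemize}
\item[(E1)] $4\det h_\nu=-1$ for each $\nu$;
\item[(E2)] continuation along each chosen loop in $Y_\nu$ fixes the matrix $h_\nu$;
\item[(E3)] $\displaystyle4\kappa_j(b,c)=\left(\frac{\pi\lambda_j}{1+\lambda_j(\alpha_j+\alpha_j')}\right)^2$ for each $j$.
\end{itemize}
It is satisfied at the point $o$ given by $b=0$, $\lambda=0$, $c=c_0$ and $h=h(0)$.

\begin{lemma}\label{solves}
For $b\in B^*$ near $0$, the point $(b,\lambda(b),c(b),h(b))$ satisfies \textup{(E1)--(E3)}. At this point, $\alpha_j$ is the number $\alpha$ of Lemma \ref{shape}(2), and
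\begin{equation}\label{length}
\frac{2\pi^2}{\ell_j}=\frac1{\lambda_j}+\alpha_j+\alpha_j'.
\end{equation}
\end{lemma}

\begin{proof}
Equations (E1) and (E2) are clear. By \eqref{limit}, Lemma \ref{shape}(2) applies, so on the $j$th neck
$$\eta=\frac{\sin\mu(\alpha-x)}\mu,\qquad 4\kappa_j=\mu^2,\qquad 0<\mu(\alpha-x)<\pi.$$
At $z_0$, the derivative $\eta_x=-\cos\mu(\alpha-x)$ tends to $-1$ as $b\to0$. So $\mu(\alpha-x)$ is small there, and $\alpha_j=\alpha$.

On the other side, $x':=\re v'=\log|t_j|-x$. In this coordinate, $\eta=\sin(\mu(\alpha'-x'))/\mu$ with
$$\alpha':=\frac\pi\mu-\alpha+\log|t_j|,$$
and again $0<\mu(\alpha'-x')<\pi$. The same argument gives $\alpha_j'=\alpha'$. Since $\mu=\ell_j/2\pi$, this is \eqref{length}, and (E3) follows.
\end{proof}

The next lemma is a version, for nodal curves, of the transversality of real projective structures studied by Faltings \cite{Fa}.

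\begin{lemma}\label{injective}
At $o$, the derivative of the system \textup{(E1)--(E3)} with respect to $(c,h)$ is injective.
\end{lemma}

\begin{proof}
Let $(\dot c,\dot h)$ be in the kernel. For small real $\epsilon$, consider the connection $P_{0,c_0+\epsilon\dot c}$ on $Y_\nu$. Let $\eta^\epsilon$ be its density with matrix $h_\nu(0)+\epsilon\dot h_\nu$, defined on the universal cover of $Y_\nu$. A dot denotes the derivative at $\epsilon=0$, and $\eta:=\eta^0$.

By (E2), $\dot\eta$ is single-valued, so $\beta:=\dot\eta/\eta$ is a real function on $Y_\nu$. By (E1) and \eqref{density},
\begin{equation}\label{linear}
\eta^2\Delta\beta=2\beta.
\end{equation}

We claim that $\beta$ is bounded. At $b=0$ and $\lambda=0$, equation (E3) says that $Q_j(0,0,0,c)=0$, which is an affine condition on $c$. Hence $\kappa=0$ at every end of $Y_\nu$, for all $\epsilon$. Let $v^\epsilon=u+\phi^\epsilon$ be the normal coordinate at such an end. In the coordinate $u$, we have
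$$\eta^\epsilon=\frac{A_0+A_1\re v^\epsilon+A_2\im v^\epsilon+A_3|v^\epsilon|^2}{|dv^\epsilon/du|}.$$
Here the $A_i$ are smooth real functions of $\epsilon$, with values $(R,-1,0,0)$ at $\epsilon=0$. The function $\phi^\epsilon$ is holomorphic at the puncture, and depends smoothly on $\epsilon$. Therefore
$$\dot\eta=\frac{\dot A_2\im v+\dot A_3|v|^2}{|dv/du|}+\big(\text{a single-valued term of size }O(|x|)\big).$$
Since $\dot\eta$ is single-valued, $\dot A_2=\dot A_3=0$. As $\eta$ is comparable to $|x|$, the claim follows.

By \eqref{linear}, $\Delta(\beta^2)\ge4\beta^2/\eta^2$. So $\beta^2$ is a bounded subharmonic function on a compact Riemann surface with finitely many punctures. It is therefore constant, and the inequality forces $\beta=0$.

Differentiating the first equation in \eqref{density} now gives $\dot Q\eta=0$. So $\sum\dot c_i\varphi_i$ vanishes on every $Y_\nu$, which means that $\dot c=0$. Finally, $\dot c=0$ and $\dot\eta=0$ imply $\dot h=0$.
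\end{proof}

\begin{proof}[Proof of the Expansion Theorem]
By Lemma \ref{injective}, we can select among the real equations in (E1)--(E3) a square subsystem whose derivative in $(c,h)$ is invertible at $o$. By the implicit function theorem, its solutions near $o$ form the graph of a real analytic map $(b,\lambda)\mapsto(c,h)$. By \eqref{limit} and Lemma \ref{solves}, the points $(b,\lambda(b),c(b),h(b))$ lie on this graph for $b\in B^*$ near $0$.

So $c(b)$ and $h(b)$ are log-convergent, and hence so are $\alpha_j$ and $\alpha_j'$. Together with \eqref{length}, this proves (1) and (2). Part (3) follows by continuing $\eta_\nu$ to the given point. Part (4) is Lemma \ref{shape}(2), with $\zeta=e^v$.
\end{proof}

Write $c(b)=\mathcal C(b,\bar b,\lambda(b))$, with $\mathcal C$ a convergent power series. Let $\tilde B$ be the universal cover of $B^*$, so that each $t_j$ lifts to a holomorphic map $\tilde B\to\LL$. A marking of one fibre gives a holomorphic map $\sigma:\tilde B\to\T$.

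\begin{cor}[Continuation]\label{continuation}
After shrinking $B$, for all $b,b'\in\tilde B$, the connection $P_{\sigma(b),\sigma(b')}$ is $P_{b,c}$ with
$$c=\mathcal C\big(b,\bar{b'},\lambda(b,b')\big),\qquad\text{where}\quad\lambda_j(b,b'):=\frac{-2}{\log t_j(b)+\bar{\log t_j(b')}}.$$
\end{cor}

\begin{proof}
The numbers $\lambda_j(b,b')$ are small, whatever the arguments of $t_j(b)$ and $t_j(b')$. Both sides are holomorphic in $b$ and antiholomorphic in $b'$ on the connected manifold $\tilde B\times\tilde B$, and they agree on the diagonal.
\end{proof}

\begin{proof}[Proof of Application \ref{wp}]
For a Kuranishi family, Serre duality identifies $\pi_*\omega^2(D)$ with the logarithmic cotangent sheaf of $B$ \cite{ACG,HK}. So we can choose the $\varphi_i$ to correspond to the forms $dt_j/t_j$ and $ds_i$. The difference between the Fuchsian connection and $P^0$ is then the $(1,0)$-form $\vartheta=\sum c_i(b)\varphi_i$ on $B^*$.

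The Weil--Petersson form is a constant multiple of $\bar\partial\vartheta$. This formula goes back to Zograf and Takhtajan \cite{ZT}. For all $(g,n)$ it is proved by McMullen \cite{Mc}, with $P_{\sigma,\sigma'}$ for fixed $\sigma'$ in place of $P^0$, and the difference of these two reference connections is holomorphic.

Since $\bar t_j\,\partial\lambda_j/\partial\bar t_j=\lambda_j^2/2$, the operators $\bar t_j\,\partial/\partial\bar t_j$ and $\partial/\partial\bar s_i$ preserve log-convergence. The claim now follows from part (1) of the Expansion Theorem.
\end{proof}

\section{Algebraic points}\label{algebraic}

We use the following form of the counting theorem of Pila and Wilkie \cite{PW}. It extends to subsets of $\CC^m$ and $\PP^m$ by passing to affine charts and to real and imaginary parts.

\begin{fact}[Pila \cite{Pi}]\label{pila}
If a definable set in $\RR^m$ contains no nonconstant semialgebraic arc, then for all $d$ and $\epsilon>0$ it has $O(H^\epsilon)$ points that are $(d,H)$-algebraic.
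\end{fact}

The graph of $e\mapsto c(e)$ is definable by the Definability Theorem, because $c_i(e)$ is obtained from the covering map by differentiation and a limit. The set $\{([\sigma],\tr(\sigma)):\sigma\in\B\}$ is definable by the Moduli Theorem, and the map from $\B$ onto it is injective. So Application \ref{count} follows from the next proposition.

\begin{prop}\label{arcs}
Neither of these two sets contains a nonconstant semialgebraic arc.
\end{prop}

\begin{proof}
In the first case, let $M$ be the space of tuples $e$. In the second case, let $M$ be the level $3$ moduli space. In both cases, $M$ is a smooth quasi-projective variety with universal covering $\T\to M$.

Suppose there is such an arc. After passing to a subarc and lifting to $M$, we obtain a real analytic semialgebraic arc $(e,h):J\to M\times\CC^m$ and a continuous lift $\sigma:J\to\T$ of $e$. Here $J$ is an interval, $e$ is nonconstant, and $h$ is $c(e)$ or $\tr(\sigma)$, respectively.

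The coordinates of $e$, $\bar e$ and $h$ are algebraic functions of the parameter. So, after shrinking $J$, there is a smooth connected affine complex curve $Z\supseteq J$ with the following properties. The maps $e$ and $h$ extend to regular maps from $Z$ to $M$ and $\CC^m$. The map $e$ also extends to an antiholomorphic map $e':Z\to M$ whose conjugate is regular.

Let $\tilde Z$ be the universal cover of $Z$. Lift $e$ and $e'$ to maps $\sigma,\sigma':\tilde Z\to\T$ that agree with the given $\sigma$ on a lift of $J$. Then $(\sigma,\sigma'):\tilde Z\to\T\times\bar\T$ is holomorphic.
\medskip

\noindent\textbf{Case 1:} $h=c(e)$. By Fact \ref{bers}(1), the accessory parameters of $P_{\sigma,\sigma'}$ are holomorphic on $\tilde Z$. They equal $h$ on the lift of $J$, and hence everywhere.

Let $\gamma$ be a deck transformation of $\tilde Z$. Write $\sigma\circ\gamma=\theta\sigma$ and $\sigma'\circ\gamma=\theta'\sigma'$, where $\theta,\theta'$ are deck transformations of $\T\to M$. Since $e$ and $h$ are single-valued on $Z$, Fact \ref{bers}(1) gives
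$$P_{\sigma,\sigma'}=P_{\theta\sigma,\theta'\sigma'}=P_{\sigma,\,\theta^{-1}\theta'\sigma'}.$$
By Fact \ref{bers}(2), $\theta^{-1}\theta'$ fixes $\sigma'$, so $\theta=\theta'$. Hence $e$ and $e'$ induce the same homomorphism $\pi_1(Z)\to\pi_1(M)$.

Choose a nonconstant coordinate $e_i:Z\to\CC\setminus\{0,1\}$. It has a zero, of some order $l\ge1$, at a puncture of $Z$. Along a small positive loop around this puncture, $e_i$ winds $l$ times about $0$ and does not wind about $1$. The same must then be true of $e_i'$. So the meromorphic function $\bar{e_i'}$ has a pole of order $l$ at the puncture. But then $e_i'$ also winds $l$ times about $1$, a contradiction.
\medskip

\noindent\textbf{Case 2:} $h=\tr(\sigma)$. Since $\T\times\bar\T$ is simply connected, the quasi-Fuchsian representations lift to a holomorphic family in $\mathrm{SL}_2(\CC)$. The traces of the elements of $\Lambda$, with suitable signs, give a holomorphic map on $\T\times\bar\T$ that equals $\tr$ on the diagonal. This map is injective, by Fact \ref{bers}(3) and the choice of $\Lambda$.

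Its composition with $(\sigma,\sigma')$ equals $h$ on the lift of $J$, and hence everywhere. So $\sigma$ descends to a holomorphic map $Z\to\T$. By Fact \ref{bers}(2), $\T$ is a bounded domain, so this map is constant. This contradicts the fact that $e$ is nonconstant.
\end{proof}

\end{document}
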